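# Optimal propagation of chaos and unconditional uniqueness for the Boltzmann equation with moderately soft potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional homogeneous Boltzmann equation without cutoff, with kinetic exponent $\gamma\in(-2,0)$ and angular exponent $\nu\in(0,2)$. When $\gamma+\nu>0$, we prove uniqueness and Lipschitz stability in the Wasserstein distance $\mathcal W_2$ for all measure solutions of finite energy. We also prove that the Kac and Nanbu particle systems converge at the optimal rate $N^{-1/2}$ in $\mathbb E\,\mathcal W_2^2$, assuming only a moment of order $q>4$. For Kac's system with bounded Fisher information, we obtain a polynomial rate throughout $\gamma\in(-2,0)$, without the condition $\gamma+\nu>0$.

## 1. Introduction

### 1.1 Setting

Let $\mathcal P_q$ be the set of probability measures on $\mathbb R^3$ with $m_q(f)=\int|v|^qf(dv)<\infty$. For $\mathbf v\in(\mathbb R^3)^N$, put $\mu_{\mathbf v}=N^{-1}\sum_i\delta_{v_i}$.

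The collision kernel is $B(|v-v_*|,\theta)\sin\theta=|v-v_*|^\gamma\beta(\theta)$, where
$$
g:=-\gamma\in(0,2),\qquad \nu\in(0,2),\qquad c_0\theta^{-1-\nu}\le\beta(\theta)\le c_1\theta^{-1-\nu}\ \text{ on }(0,\theta_0).
$$
Here $0<c_0\le c_1$, $\theta_0\in[\pi/2,\pi]$, and $\beta=0$ beyond $\theta_0$. A repulsive force $r^{-s}$ corresponds to $\gamma=(s-5)/(s-1)$ and $\nu=2/(s-1)$.

Let $H(\theta)=\int_\theta^{\theta_0}\beta$ and $G=H^{-1}$. For $u\ne0$, let $\varphi\mapsto\omega(u,\varphi)$ parametrize the unit circle of $u^\perp$ by arclength, measurably in $u$, with $\omega(-u,\varphi)=-\omega(u,\varphi)$. For $\zeta=(\xi,\varphi)\in(0,\infty)\times[0,2\pi)$, set
$$
c(u,\zeta)=-\sin^2(\theta/2)\,u+\tfrac12\sin\theta\,|u|\,\omega(u,\varphi),\qquad \theta=G(\xi|u|^g),
$$
and $c(0,\zeta)=0$. This is the change of $v$ in a collision with relative velocity $u=v-v_*$. In integrals against $d\zeta=d\varphi\,d\xi$, **the variable $\varphi$ is always integrated first**. Define
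$$
b(u)=\int c(u,\zeta)\,d\zeta,\qquad A_u\phi(x)=\int[\phi(x+c(u,\zeta))-\phi(x)]\,d\zeta,
$$
$$
\bar A\phi(v,v_*)=\tfrac12\big[A_{v-v_*}\phi(v)+A_{v_*-v}\phi(v_*)\big].
$$
A *truncation* is a Borel function $k:[0,\infty)\to[0,\infty]$. A superscript $k$ means that $c$ is replaced by $c^k=c\,\mathbf 1_{\{\xi\le k(|u|)\}}$.

A *weak solution* is a measurable family $(f_t)_{t\ge0}\subset\mathcal P_2$, with $m_2(f_t)$ locally bounded, such that
$$
\int\phi\,df_t=\int\phi\,df_0+\int_0^t\!\iint\bar A\phi\,df_s\,df_s\,ds\qquad\text{for all }\phi\in C_b^2. \tag{1.1}
$$
This class contains the weak solutions of [Xu].

Let $N\ge2$ and $K\in[1,\infty]$. Let $\mathcal N_{ij}$, $1\le i,j\le N$, be Poisson measures of intensity $N^{-1}dt\,d\zeta$, with compensated versions $\widetilde{\mathcal N}_{ij}$. The particle system is
$$
V^i_t=V^i_0+\sum_j\int_0^t\!\!\int c^K(V^i_{s-}-V^j_{s-},\zeta)\,\widetilde{\mathcal N}_{ij}(ds,d\zeta)+\frac1N\sum_j\int_0^tb^K(V^i_s-V^j_s)\,ds. \tag{1.2}
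$$

- In **Nanbu's system**, all the $\mathcal N_{ij}$ are independent. For $K<\infty$ this is the system of [Xu].
- In **Kac's system**, $\mathcal N_{ij}=\mathcal N_{ji}$, and the measures with $i\le j$ are independent.

For $K=\infty$, our statements apply to every càdlàg weak solution of (1.2) whose drift integrals converge absolutely, and $K^{1-2/\nu}$ means $0$. We write $\mu_t=\mu_{\mathbf V_t}$ and $u_{ij}=V^i-V^j$.

### 1.2 Previous results

**Uniqueness.** Fournier and Guérin [FGé] proved uniqueness among solutions in $L^1_tL^p_v$, $p>3/(3+\gamma)$. For $\nu<1$ and $\gamma+\nu>0$, Fournier and Mouhot [FMo] obtained a global solution in that class from finite entropy and a moment of order $q\ge 2$, $q>\gamma^2/(\gamma+\nu)$. Under the same assumptions, Xu [Xu] proved that it is unique among all weak solutions. Function-valued solutions are treated by energy methods in [HJ] and, for $\gamma+\nu<0$, in [DGJ].

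**Rates of chaos.** The best bounds on $\sup_{t\le T}\mathbb E\,\mathcal W_2^2(\mu_t,f_t)$ that we know for soft potentials both require $-1<\gamma<0$, $\nu<1$ and $\gamma+\nu>0$.

- For Nanbu's system, Xu [Xu] obtained $N^{-(1-6/q)(2+2\gamma)/3}+N^{-1/2}+K^{1-2/\nu}$. She assumes finite entropy and $q>\max\{6,\gamma^2/(\gamma+\nu)\}$.
- For Kac's system, Liu, Xu and Zhang [LXZ] obtained $N^{-1/3}+N^{-\ell(q,\gamma)}$, where $\ell(q,\gamma)\to2(1+\gamma)/(5+2\gamma)$ as $q\to\infty$. They assume finite Fisher information and $q>8/(1+\gamma)$.

Both rates degenerate as $\gamma\downarrow-1$. The case $\gamma\le-1$ is left open in [LXZ], where the obstruction is identified as a term $|V^1-W^1|^2|V^1-V^2|^\gamma$.

Convergence of Kac's system without a rate was proved by Fournier and Mischler [FM2] for $\gamma\in(-2,0)$, and by Tabary [Tab] for very soft potentials. Both build on the monotonicity of Fisher information [ISV]. For quantitative results on the Landau equation, see [FH, FW].

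### 1.3 New results

**Theorem 1.** *Assume $\gamma+\nu>0$. Every $f_0\in\mathcal P_2$ is the initial value of exactly one weak solution $f$. For each $T>0$ there is $C=C(T,f_0,B)$ such that every weak solution $\tilde f$ satisfies*
$$
\sup_{t\le T}\mathcal W_2(f_t,\tilde f_t)\le C\,\mathcal W_2(f_0,\tilde f_0).
$$

**Theorem 2.** *Assume $\gamma+\nu>0$ and $f_0\in\mathcal P_q$ for some $q>4$. Start Kac's or Nanbu's system from i.i.d. velocities of law $f_0$. For each $T>0$ there is $C$, independent of $N\ge2$ and $K\in[1,\infty]$, such that*
$$
\sup_{t\le T}\mathbb E\,\mathcal W_2^2(\mu_t,f_t)\le C\big(N^{-1/2}+K^{1-2/\nu}\big).
$$

Neither theorem assumes a density, finite entropy or finite Fisher information. Both allow $\gamma\le-1$ and $\nu\ge1$.

The exponent $1/2$ in Theorem 2 cannot be improved, even for $f_0\in C_c^\infty$. Indeed, suppose $f_0$ gives mass $1/2$ to each of two sets $E,E'$ at distance at least $1$. Then $\mathcal W_2^2(\mu_0,f_0)\ge|\mu_0(E)-1/2|$, whose expectation is of order $N^{-1/2}$.

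Let $I(F)=4\int|\nabla\sqrt F|^2$ denote Fisher information.

**Theorem 3.** *Let $\gamma\in(-2,0)$ and $\nu\in(0,2)$ be arbitrary, and let $f_0\in\mathcal P_q$ with $q>4$. Let $f$ be a weak solution starting from $f_0$, and let $\mathbf V$ be a Kac system with $K=\infty$ and initial law $f_0^{\otimes N}$. Suppose that*
$$
I(f_t)\le I_0,\qquad I(\operatorname{Law}\mathbf V_t)\le NI_0\qquad(t\le T). \tag{1.3}
$$
*Put $\vartheta=\frac{2+\gamma}{2(2-\gamma)}$. There are a constant $C$ independent of $N$ and an event $\Omega_N$ with $\mathbb P(\Omega_N^c)\le CN^{-\vartheta}$ such that*
$$
\sup_{t\le T}\mathbb E\big[\mathcal W_2^2(\mu_t,f_t)\mathbf 1_{\Omega_N}\big]\le CN^{-1/2},\qquad \sup_{t\le T}\mathbb E\,\mathcal W_2^2(\mu_t,f_t)\le CN^{-\vartheta}.
$$

For the inverse-power kernels of [FM2] with $\gamma\in(-2,0)$, Theorems 1.1 and 4.1 of that paper provide a solution and a Kac system satisfying (1.3) with $I_0=I(f_0)$, whenever $I(f_0)<\infty$. After the time change $t\mapsto(N-1)t/N$, their process has the characteristics of (1.2). It is therefore a weak solution of (1.2), by [JS, Theorem III.2.26].

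Thus, for inverse power laws, Theorem 2 gives the optimal rate when $3<s<5$. Theorem 3 gives what is, to our knowledge, the first rate when $7/3<s\le3$. We do not claim that $\vartheta$ is sharp, and we do not treat $\gamma\le-2$.

### 1.4 Method

We use Tanaka's coupling of collisions [Tan], and choose collision partners by optimal transport as in [FGM, FM1, CF]. The auxiliary particles are a finite-rate version of the mollified process in [Xu, Section 3], which follows [Fi, FH]. There are two main new ingredients.

1. The function $|x|^\eta$ is subharmonic on every plane, so collisions separate nearby particles. This yields bounded weights whose drift absorbs the singular factor $|V^i-V^j|^\gamma$, in the spirit of the Krylov–Zvonkin method.
2. The auxiliary particles are dependent, but at most two jump at once. Their linear statistics therefore have at most twice the i.i.d. variance. This replaces the decoupling step of [CF, LXZ], which leads to $N^{-1/3}$.

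Throughout, $T$ is fixed. Constants $C$ may depend on $B$, $T$, the reference solution $f$, the bound $I_0$ and an energy threshold $M$. They never depend on $N$, $K$, or the regularization scales $\sigma,\varepsilon$.

## 2. Preliminaries

We have $|c|=|u|\sin(\theta/2)$, and the $\varphi$-average of $c$ is $-|c|^2u/|u|^2$. Hence, for a constant $\kappa>0$,
$$
\int|c|^2d\zeta=\kappa|u|^{2-g},\qquad b(u)=-\kappa|u|^{-g}u,\qquad |b^k(u)|=\frac1{|u|}\int|c^k|^2d\zeta. \tag{2.1}
$$
Put $e^k(u)=\int|c-c^k|^2d\zeta$, so that $|b(u)-b^k(u)|=e^k(u)/|u|$. The bounds on $\beta$ give $G(\xi)\le C(1+\xi)^{-1/\nu}$ and $\xi|G'(\xi)|\le CG(\xi)$ a.e. The first of these implies, for $r>0$ and constant $K$,
$$
\int(|c|^2\wedge r^2)\,d\zeta\le Cr^{2-\nu}|u|^{\nu-g},\qquad e^K(u)\le CK^{1-2/\nu}|u|^{2-2g/\nu}. \tag{2.2}
$$
Taylor's formula gives, with $u=v-v_*$,
$$
|\bar A^k\phi|\le C\|D^2\phi\|_\infty|u|^{2-g},\qquad |\bar A\phi-\bar A^k\phi|\le C\|D^2\phi\|_\infty e^k(u). \tag{2.3}
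$$
It suffices here to take the supremum of $|D^2\phi|$ over the ball with diameter $[v,v_*]$.

Let $\mathcal L$ be the generator of either particle system. Then $\mathcal L\int\phi\,d\mu=\iint\bar A^K\phi\,d\mu\,d\mu$.

Now let $\Phi(\mu)=\iint\phi(v-w)\,d\mu\,d\mu$, with $\phi\in C_b^2$ even. A jump $\Delta\mu$ changes $\Phi$ by $2\int\phi*\mu\,d(\Delta\mu)+O(\|D^2\phi\|_\infty|c|^2N^{-2})$. By (2.3), the collisions of any symmetric set $\mathcal I$ of pairs therefore contribute to $\mathcal L\Phi$ an amount bounded in absolute value by
$$
C\|D^2\phi\|_\infty N^{-2}\sum_{(i,j)\in\mathcal I}|u_{ij}|^{2-g}. \tag{2.4}
$$

**Lemma 4.** *(a) A weak solution exists for every $f_0\in\mathcal P_2$. Every weak solution conserves momentum and energy and is $\mathcal W_2$-continuous. If $m_q(f_0)<\infty$, $q\ge 2$, then $\sup_{t\le T}m_q(f_t)<\infty$.*

*(b) Kac's system conserves energy. For either system with i.i.d. initial velocities of law $f_0\in\mathcal P_4$,*
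$$
\mathbb E\sup_{t\le T}|m_2(\mu_t)-m_2(f_0)|^2\le C/N. \tag{2.5}
$$

*Proof.* (a) By (2.3) and a cutoff, (1.1) extends to $C^2$ functions with bounded Hessian. This gives the conservation laws. Weak continuity and constant energy give $\mathcal W_2$-continuity.

For the moments, write $\langle v\rangle=(1+|v|^2)^{1/2}$ and take $\phi_R=\langle v\rangle^q\langle v/R\rangle^{2-q}$, $R\ge1$. Then $|D^2\phi_R|\le C\langle v\rangle^{-2}\phi_R$, and the right side is radially nondecreasing and doubling. So (2.3) gives $|\bar A^k\phi_R|\le C(\phi_R(v)+\phi_R(v_*))$. Apply Grönwall's lemma and let $R\to\infty$.

Weak solutions exist for data of finite energy and entropy [Vi]. For general $f_0$, mollify it. The resulting solutions have bounded energy and are weakly equicontinuous by (2.3). Since $\bar A\phi$ is continuous with subquadratic growth, any limit point solves (1.1).

(b) Since $\bar A^K|\cdot|^2=0$, the energy is a purely discontinuous local martingale. For Kac's system it has no jumps, so it is constant. For either system, the estimate on $\phi_R$ gives $\sup_{t\le T}\mathbb E\,m_4(\mu_t)\le C$. The bracket of the energy grows at rate at most $CN^{-1}(1+m_4(\mu_t))$, and its initial variance is at most $C/N$. Doob's inequality gives (2.5). ∎

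## 3. A subharmonic barrier

For $\sigma\in(0,1]$ and a truncation $k$, set
$$
\rho_\sigma(u)=(\sigma^2+|u|^2)^{1/2},\qquad n^k_\sigma(u)=|b^k(u)|\mathbf 1_{\{|u|<\sigma\}}.
$$
In the rest of this section assume $g<\nu$. Then
$$
a:=\max\{g,\ 1+\nu(g-1)/g\}<\nu .
$$
Fix $\eta\in(0,1)$ such that $p:=\nu-\eta>a$. Choose a smooth nondecreasing $\chi:(0,\infty)\to(0,2]$, equal to $r^\eta$ on $(0,1]$ and constant on $[2,\infty)$. Put $\chi_\sigma=\chi\circ\rho_\sigma$, so that $\|D^2\chi_\sigma\|_\infty\le C\sigma^{-2}$.

**Lemma 5.** *Fix $r_0\in(0,1]$. Suppose that $k(r)\ge\sigma^{-\nu}$ for $r\ge\sigma$, and put $\lambda(u)=\rho_\sigma(u)^{-g}+\sigma^{-1}n^k_\sigma(u)$. For all $u,y\in\mathbb R^3$,*
$$
A^k_u\chi_\sigma(y)\ge C^{-1}\rho_\sigma(y)^{-p}\mathbf 1_{\{|u|\ge r_0\}}-C\lambda(u)-C\big(1+\min\{|u|,|u-y|\}^2\big), \tag{3.1}
$$
*with $C$ independent of $k$ and $\sigma$.*

*Proof.* We may assume $u\ne0$. Write $\rho=\rho_\sigma(y)$, and note that $|b^k(u)|\le C\rho_\sigma(u)\lambda(u)$.

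*Case 1: $\rho\le1/5$.* Put
$$
S=\int|c^k|^2\mathbf 1_{\{|c^k|\le4\rho\}}d\zeta,\qquad J=\int\mathbf 1_{\{|c^k|>4\rho\}}d\zeta .
$$
On any affine plane, $\rho_\sigma^\eta$ has the form $(s^2+|x|^2)^{\eta/2}$ with $x\in\mathbb R^2$ and $s>0$. Its Laplacian is $\eta(s^2+|x|^2)^{\eta/2-2}(2s^2+\eta|x|^2)\ge0$.

For fixed $\xi$, the point $y+c$ describes a circle whose centre is at distance $|c|^2/|u|$ from $y$. If $|c|\le4\rho$, then $\chi_\sigma=\rho_\sigma^\eta$ on this circle. By subharmonicity, its average there is at least
$$
(\rho-|c|^2/|u|)_+^\eta\ge\rho^\eta-\rho^{\eta-1}|c|^2/|u|.
$$
If $|c|>4\rho$, then $\chi_\sigma(y+c)\ge(3\rho)^\eta$. Therefore
$$
A^k_u\chi_\sigma(y)\ge(3^\eta-1)\rho^\eta J-\rho^{\eta-1}S/|u|. \tag{3.2}
$$

Suppose $|u|\ge20\rho$. Without truncation, the rate $J_0$ of jumps larger than $4\rho$ is comparable to $|u|^{\nu-g}\rho^{-\nu}$. Since $|c|$ decreases with $\xi$, we have $J=\min\{2\pi k(|u|),J_0\}$, and $S=0$ unless $J=J_0$. By (2.2), it follows that $S\le C\rho^2J$. So there is $C_1\ge20$ such that $|u|\ge C_1\rho$ implies
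$$
A^k_u\chi_\sigma(y)\ge C^{-1}\rho^\eta J\ge C^{-1}\rho^{-p}\min\{1,|u|^{\nu-g}\}.
$$
Here we used $k(|u|)\ge\sigma^{-\nu}\ge\rho^{-\nu}$. This gives (3.1).

If instead $|u|<C_1\rho$, then $S/|u|\le|b^k(u)|\le C\rho\lambda(u)$. So (3.2) is at least $-C\lambda(u)$. The positive term in (3.1) is bounded in this case, because $|u|\ge r_0$ forces $\rho\ge r_0/C_1$.

*Case 2: $\rho>1/5$.* The positive term in (3.1) is again bounded. By (2.2), jumps larger than $\rho/3$ contribute at least $-C\rho^{-\nu}|u|^{\nu-g}$.

The remaining jumps contribute nothing if $\rho\ge3$. If $\rho<3$, they stay in $\{\rho_\sigma\ge2/15\}$, where the first two derivatives of $\chi_\sigma$ are uniformly bounded. They then contribute at least $-C(S'+S'/|u|)$, where
$$
S'=\int|c^k|^2\mathbf 1_{\{|c^k|\le1\}}d\zeta\le C|u|^{\nu-g}.
$$
For $|u|\le1$ we also have $S'/|u|\le|b^k(u)|\le C\lambda(u)$. Altogether,
$$
A^k_u\chi_\sigma(y)\ge-C\lambda(u)-C\rho^{-\nu}|u|^{\nu-g}.
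$$
Conclude using $|u|\le\rho+\min\{|u|,|u-y|\}$ and $0<\nu-g<2$. ∎

To use the positive term in (3.1), define
$$
\Theta(\mu)=\iint\big(1-e^{-|v-w|^2}\big)\mu(dv)\mu(dw).
$$
This functional is $2$-Lipschitz for $\mathcal W_2$. Let $f$ be a weak solution with $f_0$ not a Dirac mass. By conservation, no $f_t$ is a Dirac mass. By continuity, $\Theta(f_t)\ge4s_0$ on $[0,T]$ for some $s_0>0$.

Take $r_0=s_0/4$. Since $\Theta(\mu)\le4r_0^2+2\mu\{|v-x|\ge r_0\}$ for every $x$,
$$
\Theta(\mu)\ge s_0\quad\Longrightarrow\quad\inf_x\mu\{v:|v-x|\ge r_0\}\ge r_0. \tag{3.3}
$$
For any weak solution, write
$$
h(t)=\iint|v-v_*|^{-g}f_t(dv)f_t(dv_*)\in(0,\infty].
$$

**Lemma 6.** *If $g<\nu$ and $f_0$ is not a Dirac mass, then $h\in L^1(0,T)$. Moreover, $\partial_t(\chi_\varepsilon*f_t)\ge-C(1+h(t))$ for all $\varepsilon\in(0,1]$.*

*Proof.* Apply (1.1) to $\chi_\varepsilon(\cdot-x)$. On $\{|v-v_*|<\varepsilon\}$, (2.3) bounds the integrand in absolute value by $C\varepsilon^{-g}$. On the complement, undo the symmetrization and apply Lemma 5 with $\sigma=\varepsilon$ and $k=\infty\cdot\mathbf 1_{[\varepsilon,\infty)}$, for which $n^k_\varepsilon=0$. With (3.3), this gives
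$$
\partial_t(\chi_\varepsilon*f_t)(x)\ge C^{-1}\int\rho_\varepsilon(x-v)^{-p}f_t(dv)-C\iint\rho_\varepsilon(v-v_*)^{-g}df_t\,df_t-C .
$$
The second claim follows.

The left side is bounded and continuous in $(t,x)$. Its integral against $f_t$ is thus $\frac12\frac d{dt}\iint\chi_\varepsilon(v-v_*)\,df_t\,df_t$. Since $p>g$, Young's inequality absorbs the negative singular term. As $0\le\chi_\varepsilon\le2$, we obtain
$$
\int_0^T\!\iint\rho_\varepsilon(v-v_*)^{-p}df_t\,df_t\,dt\le C.
$$
Let $\varepsilon\downarrow0$ and use $p>g$ again. ∎

## 4. Weakly correlated samples

Sections 4 and 5 do not require $g<\nu$, except where stated.

Call a random vector $\mathbf Z\in(\mathbb R^3)^N$ an *$f_t$-sample* if each $Z^i$ has law $f_t$ and
$$
\operatorname{Var}\int\phi\,d\mu_{\mathbf Z}\le\frac2N\int\phi^2df_t\qquad\text{for all bounded Borel }\phi. \tag{4.1}
$$
Put $U^\mu_r(x)=\int(r+|x-x'|)^{-g}\mu(dx')$. For $\mathbf w\in(\mathbb R^3)^N$, define
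$$
\mathcal T_t(\mathbf w)=\min\ \frac1N\sum_j\int|v-w_j|^2\Big(1+U^{\mu_{\mathbf w}}_{|v-w_j|}(v)\Big)\pi^j(dv).
$$
The minimum is over probability measures $\pi^1,\dots,\pi^N$ with $N^{-1}\sum_j\pi^j=f_t$.

The integrand, taken to be $0$ at $v=w_j$, is continuous and at most $|v-w_j|^2+|v-w_j|^{2-g}$. Hence $\mathcal T_t$ is upper semicontinuous and
$$
\mathcal T_t(\mathbf w)\le\mathcal W_2^2(\mu_{\mathbf w},f_t)+\mathcal W_2^{2-g}(\mu_{\mathbf w},f_t). \tag{4.2}
$$
By compactness and measurable selection, we fix minimizers $\pi^j_{t,\mathbf w}$ that are Borel in $(t,\mathbf w)$.

**Lemma 7.** *There is a sequence $\alpha_N\to0$ such that, for every $t\le T$ and every $f_t$-sample $\mathbf Z$,*
$$
\mathbb E\,\mathcal W_2^2(\mu_{\mathbf Z},f_t)\le\alpha_N,\qquad \mathbb E\,\mathcal T_t(\mathbf Z)\le\alpha_N(1+h(t)).
$$
*If $f_0\in\mathcal P_q$ with $q>4$, one can take $\alpha_N=CN^{-1/2}$.*

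*Proof.* We use a weighted form of the multiscale matching of [DSS, FGu]. Write $f=f_t$ and $\mu=\mu_{\mathbf Z}$.

For $r\in3^{\mathbb Z}$, let $\mathcal D_r$ be the partition into cubes $Q=x_Q+[-r/2,r/2)^3$, $x_Q\in r\mathbb Z^3$. These partitions are nested, and their central cubes $Q_r^0$ exhaust $\mathbb R^3$. Put $\delta_Q=|\mu(Q)-f(Q)|$, and choose $r_*\in3^{\mathbb Z}\cap[N^{-1/2},3N^{-1/2})$.

Match as much mass as possible within each cube of $\mathcal D_{r_*}$, then within each cube of $\mathcal D_{3r_*}$, and so on. Once $Q$ has been processed, its unmatched mass is $\delta_Q$. In the limit all mass is matched.

The function $s\mapsto s^2(s+x)^{-g}$ is increasing. So a match within $Q\in\mathcal D_r$, or within its parent, costs at most $Cr^2(1+U_r^\mu(x_Q))$ per unit mass. Thus
$$
\mathcal T_t(\mathbf Z)\le Cr_*^2\sum_{Q\in\mathcal D_{r_*}}(1+U^\mu_{r_*}(x_Q))f(Q)+C\sum_{r\ge r_*}r^2\sum_{Q\in\mathcal D_r}(1+U_r^\mu(x_Q))\delta_Q. \tag{4.3}
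$$
The same bound without the terms $U$ holds for $\mathcal W_2^2(\mu,f)$.

Suppose $q>4$. We have $\mathbb EU_r^\mu=U_r^f$ and $\sum_Qf(Q)U_r^f(x_Q)\le h(t)$. The first term of (4.3) therefore has expectation at most $C(1+h(t))/N$. For $r\ge r_*$ we have $r^{-g}\le N$, so (4.1) gives
$$
\|U_r^\mu(x)\|_{L^2(\mathbb P)}\le1+U_r^f(x),\qquad\|\delta_Q\|_{L^2(\mathbb P)}\le(2f(Q)/N)^{1/2}.
$$

Let $r\le1$. Then $U_r^f\le1+U'$, where $U'$ is the part of the integral over $|x-x'|\le1$, and $\sum_QU'(x_Q)\le Cr^{-3}$. Cauchy–Schwarz gives
$$
\sum_QU'(x_Q)f(Q)^{1/2}\le Cr^{-3/2}h(t)^{1/2},\qquad \sum_Qf(Q)^{1/2}\le C\Big(\sum_Q\langle x_Q\rangle^{-q}\Big)^{1/2}\le Cr^{-3/2}.
$$
So scale $r$ contributes at most $CN^{-1/2}r^{1/2}(1+h(t))$ to the expectation.

Let $r>1$. Then $U_r^\mu\le1$ and $\delta_{Q_r^0}\le\sum_{Q\ne Q_r^0}\delta_Q$. Cauchy–Schwarz gives $\sum_{Q\ne Q_r^0}f(Q)^{1/2}\le Cr^{-q/2}$. So scale $r$ contributes at most $CN^{-1/2}r^{2-q/2}$.

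Both series converge. For $\mathcal W_2^2$, the same computation does not involve $h$.

Finally, suppose only $f_0\in\mathcal P_2$, and consider the unweighted bound. At each fixed scale, $\mathbb E\sum_Q\delta_Q\to0$ uniformly in $t$, by tightness and (4.1). Also $\mathbb E\sum_Q\delta_Q\le\min\{2,4f((Q_r^0)^c)\}$. The scales $r<1/R$ and $r>R$ therefore contribute at most
$$
CR^{-2}+C\int_{|v|\ge R/2}|v|^2df_t .
$$
This tends to $0$ as $R\to\infty$, uniformly in $t\le T$, by $\mathcal W_2$-continuity. This proves the first bound, and (4.2) gives the second after enlarging $\alpha_N$. ∎

## 5. The coupling

Let $f$ be a weak solution with $h\in L^1(0,T)$. Let $\mathbf V$ be either particle system, with i.i.d. initial velocities of law $\tilde f_0\in\mathcal P_2$. Assume that $K=\infty$ or $g<\nu$. Fix $0<\varepsilon\le\sigma\le1$.

### 5.1 Auxiliary particles

Let $\psi$ be a smooth even probability density supported in the unit ball. Put $\psi_\varepsilon=\varepsilon^{-3}\psi(\cdot/\varepsilon)$, $f_t^\varepsilon=f_t*\psi_\varepsilon$, and
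$$
\Pi_t(x,dv)=\psi_\varepsilon(x-v)f_t(dv)/f_t^\varepsilon(x),
$$
with $\Pi_t(x,\cdot)=\delta_x$ if $f_t^\varepsilon(x)=0$. This probability measure is carried by $\{|v-x|\le\varepsilon\}$.

By (2.2), we can choose a finite $L\ge\varepsilon^{-\nu}$ such that $\tilde k=L\mathbf 1_{[\varepsilon,\infty)}$ satisfies
$$
e^{\tilde k}(u)\le\kappa|u|^{2-g}\mathbf 1_{\{|u|<\varepsilon\}}+\varepsilon^3|u|^2. \tag{5.1}
$$

For nonzero $u,\tilde u$, choose measurably a rotation $O$ of least angle taking $u/|u|$ to $\tilde u/|\tilde u|$. Given $\zeta=(\xi,\varphi)$, define $\tilde\zeta=(\xi,\tilde\varphi)$ by $\omega(\tilde u,\tilde\varphi)=O\omega(u,\varphi)$. If either vector vanishes, take $\tilde\zeta=\zeta$. The map $\varphi\mapsto\tilde\varphi$ preserves Lebesgue measure.

Enlarge the probability space so that the pairs $(V_0^i,W_0^i)$ are i.i.d. optimal couplings of $\tilde f_0$ and $f_0^\varepsilon$. At each atom $(t,\zeta)$ of $\mathcal N_{ij}$ with $\xi\le L$, including when $i=j$, draw independently
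$$
v\sim\Pi_t(W^i_{t-},\cdot),\qquad v_*\sim\pi^j_{t,\mathbf W_{t-}}.
$$
Put $u=V^i_{t-}-V^j_{t-}$ and $\tilde u=v-v_*$, and add $c^{\tilde k}(\tilde u,\tilde\zeta)$ to $W^i$. There are finitely many such atoms in $[0,T]$, so this defines $\mathbf W$. From now on, $\mathcal L$ denotes the generator of $(\mathbf V,\mathbf W)$.

Since $N^{-1}\sum_j\pi^j=f_t$, each $W^i$ is a Markov process in the full filtration, with the bounded generator
$$
\mathcal B_t\phi(x)=\iint A^{\tilde k}_{v-v_*}\phi(x)\,\Pi_t(x,dv)f_t(dv_*).
$$

**Lemma 8.** *For fixed $N$, $t\le T$ and $R>0$,*
$$
\limsup_{\varepsilon\to0}\mathbb E\big[\mathcal T_t(\mathbf W_t)\mathbf 1_{\{m_2(\mu_{\mathbf W_t})\le R\}}\big]\le\alpha_N(1+h(t)).
$$
*The same holds for $\mathcal W_2^2(\mu_{\mathbf W_t},f_t)$ in place of $\mathcal T_t(\mathbf W_t)$, with right side $\alpha_N$.*

*Proof.* Let $P_{s,t}$ be the transition operators of $\mathcal B$. For bounded Borel $\phi$,
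$$
\int\mathcal B_t\phi\,df_t^\varepsilon=\iint\bar A^{\tilde k}(\phi*\psi_\varepsilon)\,df_t\,df_t .
$$
By (1.1) and (2.3), this differs from $\frac d{dt}\int\phi\,df_t^\varepsilon$ by at most $C\varepsilon^{-2}\|\phi\|_\infty\iint e^{\tilde k}\,df_t\,df_t$. Duhamel's formula and (5.1) give
$$
\|\operatorname{Law}W_t^i-f_t^\varepsilon\|_{TV}\le C\varepsilon+C\int_0^T\!\iint_{|v-v_*|<\varepsilon}|v-v_*|^{-g}df_s\,df_s\,ds.
$$
This tends to $0$ because $h\in L^1$. Hence $\operatorname{Law}W_t^i\to f_t$ weakly.

The processes $M_s^i=P_{s,t}\phi(W_s^i)$, $s\le t$, are bounded martingales of finite variation. Their initial values are independent, and at most two of them jump at any time. Consequently,
$$
\begin{aligned}
\operatorname{Var}\sum_i\phi(W_t^i)&=\sum_i\operatorname{Var}M_0^i+\mathbb E\sum_{s\le t}\Big(\sum_i\Delta M_s^i\Big)^2\\
&\le2\sum_i\Big(\operatorname{Var}M_0^i+\mathbb E\sum_{s\le t}(\Delta M^i_s)^2\Big)=2\sum_i\operatorname{Var}\phi(W_t^i).
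\end{aligned}
$$
Thus $\mathbf W_t$ is tight as $\varepsilon\to0$, and each limit in law satisfies (4.1) for $\phi\in C_b$. By density in $L^2(f_t)$, each limit is an $f_t$-sample. The functions of $\mathbf W_t$ in the statement are bounded and upper semicontinuous. The portmanteau theorem and Lemma 7 finish the proof. ∎

### 5.2 Growth of the distance

Put
$$
d_i=V^i-W^i,\qquad D_i=|d_i|^2+\sigma^2,\qquad D=\frac1N\sum_iD_i,
$$
and, for $s>0$,
$$
P_i^s=\frac1N\sum_{j\ne i}\rho_\sigma(u_{ij})^{-s},\qquad\widetilde P_i^s=\int\rho_\varepsilon(W^i-v_*)^{-s}f_t(dv_*).
$$
Write $\int\cdot\,d\mathcal J$ for integration against the jump intensity of $(\mathbf V,\mathbf W)$ at the current time and state. Set
$$
\mathcal G_i=|d_i|\,\Big|\int\Delta d_i\,d\mathcal J\Big|+\int|\Delta d_i|^2d\mathcal J,
$$
so that $\mathcal LD_i\le2\mathcal G_i$.

**Lemma 9.** *Whenever $m_2(\mu_t)\le M$ and $D\le1$,*
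$$
\frac1N\sum_i\mathcal G_i\le\frac CN\sum_iD_i(P_i^g+\widetilde P_i^g)+\frac C{N^2}\sum_{i\ne j}|d_i|\,n_\sigma^K(u_{ij})+C\big(\mathcal T_t(\mathbf W)+K^{1-2/\nu}+\varepsilon^{2-g}\big). \tag{5.2}
$$

*Proof.* **Step 1: untruncated collisions.** Let $r$ and $R$ be the smaller and the larger of $|u|,|\tilde u|$. We claim that
$$
\int|c(u,\zeta)-c(\tilde u,\tilde\zeta)|^2d\zeta\le C|u-\tilde u|^2R^{-g},\qquad|b(u)-b(\tilde u)|\le C|u-\tilde u|(rR)^{-g/2}. \tag{5.3}
$$
If $|u-\tilde u|\ge R/2$, bound each term separately by (2.1), using $r^{1-g/2}\le R^{1-g/2}$.

Otherwise the segment $[u,\tilde u]$ stays at distance at least $R/2$ from $0$, which gives the bound on $b$. Also $\|O-\mathrm{Id}\|\le C|u-\tilde u|/R$. Together with $\xi|G'(\xi)|\le CG(\xi)$, this gives
$$
|c(u,\zeta)-c(\tilde u,\tilde\zeta)|\le CG\big(\xi(R/2)^g\big)|u-\tilde u|.
$$
Squaring and integrating proves (5.3).

**Step 2: truncated collisions.** Set
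$$
\Delta=c^K(u,\zeta)-c^{\tilde k}(\tilde u,\tilde\zeta),\qquad\Gamma=\frac{(|u-\tilde u|+\sigma)^2}{(\rho_\sigma(u)+\rho_\varepsilon(\tilde u))^g}.
$$
We claim that, for every $d\in\mathbb R^3$,
$$
\begin{aligned}
|d|\Big|\int\Delta\,d\zeta\Big|+\int|\Delta|^2d\zeta\le{}&C(|d|^2+\sigma^2)\big(\rho_\sigma(u)^{-g}+\rho_\varepsilon(\tilde u)^{-g}\big)+|d|\,n_\sigma^K(u)\\
&+C\big(\Gamma+e^K(u)+e^{\tilde k}(\tilde u)\big).
\end{aligned} \tag{5.4}
$$
Considering $R\ge\sigma$ and $R<\sigma$ separately shows that $|u-\tilde u|^2R^{-g}\le C\Gamma$. With (5.3), this bounds $\int|\Delta|^2$.

For the drift, let $u'=u$ if $|u|\ge\sigma$, and otherwise let $u'$ be any vector of length $\sigma$. Define $\tilde u'$ in the same way at scale $\varepsilon$. Then $|u'|\asymp\rho_\sigma(u)$, $|\tilde u'|\asymp\rho_\varepsilon(\tilde u)$ and $|u'-\tilde u'|\le|u-\tilde u|+4\sigma$. By (5.3) and Young's inequality,
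$$
|d|\,|b(u')-b(\tilde u')|\le C|d|^2\big(\rho_\sigma(u)^{-g}+\rho_\varepsilon(\tilde u)^{-g}\big)+C\Gamma .
$$
If $|u|\ge\sigma$, then
$$
|d|\,|b^K(u)-b(u')|=|d|\,e^K(u)/|u|\le\kappa|d|^2|u|^{-g}+e^K(u).
$$
If $|u|<\sigma$, the left side is at most $|d|\,n_\sigma^K(u)+\kappa(|d|^2+\sigma^2)\sigma^{-g}$. The same two bounds apply to $\tilde u$ at scale $\varepsilon$, where $n_\varepsilon^{\tilde k}=0$. This proves (5.4).

**Step 3: averaging.** For $i\ne j$, apply (5.4) with $d=d_i$, $u=u_{ij}$ and $\tilde u=v-v_*$. Put $\delta=|W^j-v_*|$. We have
$$
u-\tilde u=d_i-d_j+(W^i-v)-(W^j-v_*),\qquad|W^i-v|\le\varepsilon.
$$
In particular, $\rho_\varepsilon(\tilde u)$ and $\rho_\varepsilon(W^i-v_*)$ agree within a factor $2$.

If $\delta\le2(|d_i|+|d_j|+\sigma)$, then $\Gamma\le C(D_i+D_j)\rho_\sigma(u_{ij})^{-g}$.

Otherwise $|u-\tilde u|\ge\delta/2$ and $|u-\tilde u|+\sigma\le2\delta$. Then $\rho_\sigma(u)+\rho_\varepsilon(\tilde u)$ is at least $\delta/2$ and at least $|W^i-v_*|/2$. Hence
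$$
\Gamma\le C\delta^2(\delta+|W^i-v_*|)^{-g}. \tag{5.5}
$$

For $i=j$, only $W^i$ jumps, and only if $|\tilde u|\ge\varepsilon$. Since $|\tilde u|\le\delta+\varepsilon$, (2.1) bounds the left side of (5.4) by
$$
C\big(|d_i|^2\rho_\varepsilon(\tilde u)^{-g}+\delta^{2-g}+\varepsilon^{2-g}\big).
$$
Here $\delta=|W^i-v_*|$, so $\delta^{2-g}$ is also bounded by the right side of (5.5).

Now average over $i,j,v,v_*$. The right side of (5.5) averages to at most $C\mathcal T_t(\mathbf W)$. The terms $D_j\rho_\sigma(u_{ij})^{-g}$ are handled by exchanging $i$ and $j$. The truncation errors are bounded by (2.2) and (5.1), since $m_2(\mu_{\mathbf W})\le2M+2$. ∎

## 6. Proofs of Theorems 1 and 2

**Proposition 10.** *Assume $g<\nu$. Let $f$ be any weak solution with $f_0$ not a Dirac mass. Start either particle system from i.i.d. velocities of law $\tilde f_0\in\mathcal P_2$. For $M>0$, put $\tau_M=\inf\{t:m_2(\mu_t)>M\}$ and*
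$$
\alpha=\mathcal W_2^2(f_0,\tilde f_0)+\alpha_N+N^{-1}+K^{1-2/\nu}+\mathbb P(\tau_M\le T).
$$
*Then $\sup_{t\le T}\mathbb E[1\wedge\mathcal W_2^2(\mu_t,f_t)]\le C\alpha$, with $C$ independent of $\tilde f_0$.*

*Proof.* By Lemma 6, the coupling of Section 5 is available. Take $\sigma=K^{-1/\nu}$ if $K<\infty$, and $\sigma=\varepsilon$ if $K=\infty$. We will let $\varepsilon\to0$ with $N$ and $K$ fixed. Define
$$
\tau_V=\tau_M\wedge\inf\{t:\Theta(\mu_t)<s_0\},\qquad\tau=\tau_V\wedge\inf\{t:D(t)>1\}.
$$

**Step 1: close pairs.** Put $\mathcal Q=0$ if $K<\infty$, and
$$
\mathcal Q=\sum_{i\ne j}|u_{ij}|^{-g}\mathbf 1_{\{0<|u_{ij}|<\sigma\}}\qquad\text{if }K=\infty.
$$
Then
$$
\sigma^{-1}n_\sigma^K(u_{ij})\le C\rho_\sigma(u_{ij})^{-a}+C\mathcal Q. \tag{6.1}
$$
For $K=\infty$ this follows from (2.1). For $K<\infty$, use $|b^K(u)|\le C\min\{K|u|,|u|^{1-g}\}$. When $|u|<\sigma$, this is at most $C\sigma^{1-g}$ if $g\le1$, and at most $CK^{1-1/g}$ if $g>1$. In either case the bound is $C\sigma^{1-a}$.

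**Step 2: the weights.** Define
$$
X_i=\frac1N\sum_{j\ne i}\chi_\sigma(u_{ij}),\qquad Y_i=(\chi_\varepsilon*f_t)(W^i),\qquad Z_i=1+X_i+\bar X+Y_i\in[1,7],
$$
where a bar denotes the average over $i$. For Nanbu's system,
$$
\mathcal L\chi_\sigma(u_{ij})=\frac1N\sum_{l\ne i}A^K_{u_{il}}\chi_\sigma(u_{ij})+\frac1N\sum_{l\ne j}A^K_{u_{jl}}\chi_\sigma(u_{ji}). \tag{6.2}
$$
In Kac's system, a collision between $i$ and $j$ preserves $|u_{ij}|$. So the two corresponding terms of (6.2) are replaced by $0$. In those terms $u=y$, and the right side of (3.1) is nonpositive for $u=y$ once $C$ is large. We may therefore use the lower bound (3.1) term by term for both systems.

In the first sum of (6.2), bound the minimum in (3.1) by $|u_{il}-u_{ij}|=|u_{jl}|$. In the second, bound it by $|u_{jl}|$ and discard the positive term. Before $\tau_V$, (3.3) and (6.1) give
$$
\mathcal LX_i\ge C^{-1}P_i^p-C(1+P_i^a+\bar P^a+\mathcal Q).
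$$
Add to this inequality its average over $i$. Since $p>a$, Young's inequality gives
$$
\mathcal L(X_i+\bar X)\ge C^{-1}P_i^p-C(1+\mathcal Q).
$$

Next,
$$
\mathcal LY_i=\iiint A^{\tilde k}_{v-v_*}\chi_\varepsilon(W^i-v')\,\Pi_t(W^i,dv)f_t(dv_*)f_t(dv').
$$
Lemma 5 applies at scale $\varepsilon$, with $n_\varepsilon^{\tilde k}=0$ and $|u-y|\le|v'-v_*|+1$. It gives $\mathcal LY_i\ge C^{-1}\widetilde P_i^p-C(1+\widetilde P_i^g)$. Lemma 6 bounds $\partial_tY_i$ from below. Altogether, before $\tau_V$,
$$
(\partial_t+\mathcal L)Z_i\ge C^{-1}(P_i^p+\widetilde P_i^p)-C(1+h(t)+\mathcal Q). \tag{6.3}
$$

**Step 3: $\mathcal Q$ is negligible.** Suppose $K=\infty$. The quantity $\bar X$ differs from $\iint\chi_\sigma(v-w)\,d\mu_t\,d\mu_t$ by a constant. By (2.4), collisions with $|u_{ij}|<\sigma$ contribute at least $-C\bar P^g$ to $\mathcal L\bar X$.

For the other collisions, repeat Step 2 with $k=\infty\cdot\mathbf 1_{[\sigma,\infty)}$, for which $n_\sigma^k=0$. We obtain $\mathcal L\bar X\ge C^{-1}\bar P^p-C$ before $\tau_V$.

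Now $0\le\bar X\le2$, and $\tau_V$ does not depend on $\sigma$. Itô's formula and monotone convergence as $\sigma\downarrow0$ give
$$
\mathbb E\int_0^{T\wedge\tau_V}\frac1{N^2}\sum_{i\ne j}|u_{ij}|^{-p}dt\le C.
$$
Consequently,
$$
\mathbb E\int_0^{T\wedge\tau_V}\mathcal Q\,dt\le CN^2\sigma^{p-g}\longrightarrow0\qquad(\sigma=\varepsilon\to0). \tag{6.4}
$$

**Step 4: the weighted distance.** Put $w_i=50-Z_i^2\in[1,49]$. The product rule for jump generators gives
$$
\begin{aligned}
(\partial_t+\mathcal L)(w_iD_i)={}&-2Z_iD_i(\partial_t+\mathcal L)Z_i-D_i\int(\Delta Z_i)^2d\mathcal J\\
&+w_i\mathcal LD_i+\int\Delta w_i\,\Delta D_i\,d\mathcal J.
\end{aligned}
$$
We have $|\Delta w_i|\le\min\{14|\Delta Z_i|,48\}$ and $\Delta D_i=2d_i\cdot\Delta d_i+|\Delta d_i|^2$. Hence
$$
|\Delta w_i\,\Delta D_i|\le D_i(\Delta Z_i)^2+C|\Delta d_i|^2.
$$
The terms involving $(\Delta Z_i)^2$ cancel, and (6.3) yields
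$$
(\partial_t+\mathcal L)(w_iD_i)\le-C^{-1}D_i(P_i^p+\widetilde P_i^p)+C(1+h+\mathcal Q)D_i+C\mathcal G_i.
$$

Average over $i$, and use Lemma 9, (6.1) and $|d_i|\le D_i/\sigma$. Since $p>a\ge g$, the negative term absorbs those involving $P_i^g$, $P_i^a$ and $\widetilde P_i^g$, up to $CD$. Thus $\mathcal E=N^{-1}\sum_iw_iD_i$ satisfies, before $\tau$,
$$
(\partial_t+\mathcal L)\mathcal E\le C(1+h)\mathcal E+C\big(\mathcal Q+\mathcal T_t(\mathbf W)+K^{1-2/\nu}+\varepsilon^{2-g}\big).
$$

Apply Itô's formula to $\exp(-C\int_0^t(1+h))\,\mathcal E$, stopped at $\tau$. This process is nonnegative, so localization and Fatou's lemma remove the local martingale. Recall that $D\le\mathcal E\le49D$ and $\mathbb ED(0)=\mathcal W_2^2(\tilde f_0,f_0^\varepsilon)+\sigma^2$.

Before $\tau$ we have $m_2(\mu_{\mathbf W})\le2M+2$, so $\mathcal T_t(\mathbf W)$ is bounded. Lemma 8, the reverse Fatou lemma in $t$, and (6.4) now give
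$$
\limsup_{\varepsilon\to0}\ \sup_{t\le T}\mathbb ED(t\wedge\tau)\le C\alpha. \tag{6.5}
$$
Let $E_t=\{t\le\tau,\ m_2(\mu_t)\le M,\ D(t)\le1\}$. Since $\mathcal W_2^2(\mu_t,f_t)\le2D(t)+2\mathcal W_2^2(\mu_{\mathbf W_t},f_t)$, Lemma 8 also gives
$$
\limsup_{\varepsilon\to0}\mathbb E\big[\mathcal W_2^2(\mu_t,f_t)\mathbf 1_{E_t}\big]\le C\alpha\qquad(t\le T). \tag{6.6}
$$

**Step 5: removing the stopping time.** By (2.4), the drift of $\Theta(\mu_t)$ is bounded by a constant $C_2$ before $\tau_M$. Its jumps are at most $C|c|/N$. Its martingale part $\mathcal M$ therefore satisfies $\mathbb E\sup_{t\le T\wedge\tau_M}\mathcal M_t^2\le C/N$.

Fix a finite grid of $[0,T]$, containing $0$, with mesh at most $s_0/C_2$. Suppose that $\tau\le T<\tau_M$ and $D(\tau)<1$. Then $\Theta(\mu_\tau)\le s_0$ by right-continuity.

Let $t_l$ be the last grid point not exceeding $\tau$. The event $E_{t_l}$ occurs, and either $\sup_{t\le T}|\mathcal M_t|\ge s_0/2$ or $\Theta(\mu_{t_l})\le3s_0$. The second alternative implies $\mathcal W_2(\mu_{t_l},f_{t_l})\ge s_0/2$.

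Markov's inequality, (6.5), and (6.6) at the grid points give $\limsup_{\varepsilon\to0}\mathbb P(\tau\le T)\le C\alpha$. Since $\{\tau>T\}\subset E_t$, this and (6.6) prove the proposition. ∎

**Proof of Theorem 1.** Existence is Lemma 4. If either $f_0$ or $\tilde f_0$ is a Dirac mass, the conservation laws show that the corresponding solution is stationary and that $\mathcal W_2(f_t,\tilde f_t)$ is constant.

Otherwise, first suppose $\mathcal W_2(f_0,\tilde f_0)\le1$. Take Kac's system with $K=N$ and initial law $\tilde f_0^{\otimes N}$. Put $M=2m_2(f_0)+3>m_2(\tilde f_0)$. Conservation of energy and the law of large numbers give $\mathbb P(\tau_M\le T)\to0$.

Proposition 10 with reference solution $\tilde f$ shows that $\mathcal W_2(\mu_t,\tilde f_t)\to0$ in probability. Applying it with reference solution $f$ and letting $N\to\infty$, we get
$$
1\wedge\mathcal W_2^2(f_t,\tilde f_t)\le C\,\mathcal W_2^2(f_0,\tilde f_0),
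$$
with $C$ independent of $\tilde f$. Conservation of energy also gives
$$
\mathcal W_2(f_t,\tilde f_t)\le2m_2(f_0)^{1/2}+\mathcal W_2(f_0,\tilde f_0).
$$
This removes both the truncation at $1$ and the restriction on the initial distance. Taking $\tilde f_0=f_0$ gives uniqueness, so $C$ depends on $f$ only through $f_0$. ∎

**Proof of Theorem 2.** The case of a Dirac mass is trivial. Otherwise, apply Proposition 10 with $\tilde f_0=f_0$ and $M=m_2(f_0)+1$. Lemma 7 gives $\alpha_N=CN^{-1/2}$, and (2.5) gives $\mathbb P(\tau_M\le T)\le C/N$.

Since $\mathcal W_2^2(\mu_t,f_t)\le2m_2(\mu_t)+2m_2(f_0)$, we have
$$
\mathcal W_2^2(\mu_t,f_t)\le C\big(1\wedge\mathcal W_2^2(\mu_t,f_t)\big)+2|m_2(\mu_t)-m_2(f_0)|. \tag{6.7}
$$
By (2.5), the last term has expectation at most $CN^{-1/2}$. ∎

## 7. Proof of Theorem 3

We replace the barrier by Hardy's inequality in $\mathbb R^3$:
$$
\int|v-x|^{-2}F(v)\,dv\le4\int|\nabla\sqrt F|^2dv.
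$$
By (1.3), it gives $h(t)\le1+I_0$, so Section 5 applies. It also gives
$$
\widetilde P_i^g\le1+I_0,\qquad f_t(B(x,s))\le I_0s^2,\qquad\frac1{N^2}\sum_{i\ne j}\mathbb E|u_{ij}|^{-2}\le I_0. \tag{7.1}
$$
Take $\sigma=N^{-1/4}$, and put $\Lambda_s=\max_iP_i^s$.

**Step 1: $\mathbb E\Lambda_2\le C$ at each time.** We use a soft maximum and a leave-one-out comparison, a device familiar from differential privacy [BNS]. Put
$$
x_i=\sum_{j\ne i}\sigma^2\rho_\sigma(u_{ij})^{-2},\qquad p_i=\frac{e^{x_i}}{\sum_le^{x_l}}.
$$
The entropy of $(p_i)$ is at most $\log N$, so $\max_ix_i\le\log N+\sum_ip_ix_i$.

Let $(p_i^{(j)})_{i\ne j}$ be the same probability vector computed after deleting particle $j$. Each summand of $x_i$ lies in $[0,1]$, so $p_i\le e\,p_i^{(j)}$. Moreover, $p^{(j)}$ is a function of $(V^l)_{l\ne j}$ only.

Let $F$ be the density of $\mathbf V_t$. Hardy's inequality in the variable $v_j$ gives
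$$
\mathbb E\sum_ip_ix_i\le e\sigma^2\sum_j\mathbb E\sum_{i\ne j}p_i^{(j)}|u_{ij}|^{-2}\le4e\sigma^2\sum_j\int|\nabla_j\sqrt F|^2\le e\sigma^2NI_0.
$$
Dividing by $N\sigma^2$, we obtain $\mathbb E\Lambda_2\le N^{-1/2}\log N+eI_0$.

**Step 2: interpolation.** Write $z_t=\mathcal W_2(\mu_t,f_t)$. An optimal plan moves at most mass $z_t$ farther than $z_t^{1/2}$. By (7.1),
$$
\mu_t(B(x,s))\le C\big((s^2\wedge1)+z_t\big).
$$
Integrating against $g(r+s)^{-g-1}ds$ gives $U_r^{\mu_t}\le C+Cr^{-g}z_t$ for every $r>0$. Also $\rho_\sigma(u)^{-g}\le C(r+|u|)^{-g}+r^{2-g}\rho_\sigma(u)^{-2}$. Hence, for a constant $C_3$ independent of $r$,
$$
\Lambda_g\le C_3+Cr^{-g}z_t+r^{2-g}\Lambda_2. \tag{7.2}
$$

**Step 3: the stopped estimate.** Let $M=m_2(f_0)+1$, and now define
$$
\tau_V=\tau_M\wedge\inf\Big\{t:\int_0^t\Lambda_g\,ds\ge C_3T+1\Big\},\qquad\tau=\tau_V\wedge\inf\{t:D(t)>1\}.
$$
For $0<|u|<\sigma$, Young's inequality and $g<2$ give
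$$
|d|\,|u|^{1-g}\le|d|^2\sigma^{-g}+\sigma^g|u|^{2-2g}\le C|d|^2\rho_\sigma(u)^{-g}+\sigma^2|u|^{-2}.
$$
So Lemma 9 yields, before $\tau$,
$$
\mathcal LD\le C(1+\Lambda_g)D+C\mathcal T_t(\mathbf W)+\frac{C\sigma^2}{N^2}\sum_{i\ne j}|u_{ij}|^{-2}+C\varepsilon^{2-g}.
$$
Apply Itô's formula to $\exp(-C\int_0^t(1+\Lambda_g))D$. The exponential is bounded below up to $T\wedge\tau$. As in (6.5), Lemmas 7 and 8 and (7.1) give
$$
\limsup_{\varepsilon\to0}\mathbb ED(t\wedge\tau)\le CN^{-1/2}.
$$
On $\{t<\tau\}$, use $z_t^2\le2D(t)+2\mathcal W_2^2(\mu_{\mathbf W_t},f_t)$ and Lemma 8. On $\{\tau\le t<\tau_V\}$, we have $z_t^2\le C\le CD(t\wedge\tau)$. Since $\tau_V$ does not depend on $\varepsilon$, we conclude that
$$
\sup_{t\le T}\mathbb E\big[z_t^2\mathbf 1_{\{t<\tau_V\}}\big]\le CN^{-1/2}. \tag{7.3}
$$

**Step 4: the exceptional event.** Set $\Omega_N=\{\tau_V>T\}$. If $\tau_V\le T<\tau_M$, then (7.2) implies
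$$
Cr^{-g}\int_0^{T\wedge\tau_V}z_t\,dt+r^{2-g}\int_0^T\Lambda_2\,dt\ge1.
$$
Use Chebyshev's inequality and (7.3) for the first term, Step 1 for the second, and (2.5) for $\tau_M$. This gives
$$
\mathbb P(\Omega_N^c)\le C\big(r^{-2g}N^{-1/2}+r^{2-g}+N^{-1}\big).
$$
The choice $r=N^{-1/(2(2+g))}$ makes the right side at most $CN^{-\vartheta}$. The first estimate of Theorem 3 follows from (7.3). The second then follows from (6.7) and (2.5). ∎
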